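\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\D}{\mathbb D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}

\begin{document}
\title[Fej\'er polynomials and Smale's problem]{Fej\'er polynomials and the sharp order in Smale's mean value problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_d$ be the best constant in Smale's mean value inequality for polynomials of degree $d$. The difference $4-K_d$ is shown to have the exact order $\sqrt{\log\log\log d/\log d}$. The upper estimate for $K_d$ rests on non-negative trigonometric polynomials of Fej\'er type with prescribed zeros. The matching examples are built from a spirallike mapping of the unit disc.
\end{abstract}
\maketitle

\section{Introduction}

Many questions about polynomials become covering problems once the polynomial is viewed as a mapping. The Koebe quarter theorem then gives an answer valid in all degrees, and the difficulty is to see how much is gained by fixing the degree.

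A well-known case is Smale's inequality \cite{Sm}. For a polynomial $p(z)=z+a_2z^2+\dots+a_dz^d$ of degree $d\ge2$,
$$
S(p):=\min\left\{\left|\frac{p(b)}{b}\right|:\ p'(b)=0\right\}\le4 .
$$
In 1981 Smale asked for the best constant and suggested $1$ or $1-1/d$. Let $K_d$ be the supremum of $S(p)$ in degree $d$. Beardon, Minda and Ng \cite{BMN} and Conte, Fujikawa and Lakic \cite{CFL} proved, respectively,
$$
K_d\le4^{\frac{d-2}{d-1}},\qquad K_d\le4\,\frac{d-1}{d+1}
$$
(see also \cite{FS}). For large $d$ the best upper estimate known to us is Crane's \cite{Cr}:
$$
K_d\le4-\frac{2.263}{\sqrt d},\qquad d\ge8 .
$$
In 2026 the conjecture turned out to be false. Counterexamples are given by Adamczewski and Colbrook \cite{AC}, and Goel \cite{Go} showed that $\sup_dK_d=4$. What the degree contributes is therefore the difference $4-K_d$.

Here the order of this difference is found. For all large $d$,
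\begin{equation}\label{main}
4-C\sqrt{\frac{\log\log\log d}{\log d}}\ \le\ K_d\ \le\ 4-c\sqrt{\frac{\log\log\log d}{\log d}} .
\end{equation}
Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line.

The upper estimate uses an idea of Dmitrishin, Khamitova, Korenovskyi and Stokolos \cite{DKKS}, who solved a covering problem for polynomial mappings arising in delayed feedback control. They record the points where the boundary curve meets an axis as factors $\cos t-\cos t_j$ of a trigonometric polynomial, move the nodes $t_j$, and arrive at Fej\'er's inequality \cite{Fe}
\begin{equation}\label{fejer}
\frac1{2\pi}\int_{-\pi}^{\pi}Q(t)\cos t\,dt\le\cos\frac{\pi}{N+2}
\end{equation}
for non-negative trigonometric polynomials $Q$ of degree $N$ with mean $1$. In Smale's problem the nodes will be the points where a certain boundary curve returns to the vicinity of the origin. A polynomial of Fej\'er type shows that there must be many returns, while the degree limits their number.

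\section{Mean values and extremal properties of polynomial mappings}

Call a function \emph{normalized} if it vanishes at $0$ and has derivative $1$ there. By affine changes of variables, $K_d$ is the least constant such that for every polynomial $p$ of degree $d$ and every non-critical point $z$ there is a critical point $b$ with
$$
|p(z)-p(b)|\le K_d\,|p'(z)|\,|z-b| .
$$
The results quoted above lead to the following questions.\medskip

{\bf Problem 1.} Find the order of $4-K_d$ as $d\to\infty$.\medskip

{\bf Problem 2.} (Inverse to Problem 1.) Let $d(\varepsilon)$ be the least degree of a normalized polynomial with $S(p)\ge4(1-\varepsilon)$. Find the order of $\log d(\varepsilon)$ as $\varepsilon\to0$.\medskip

{\bf Problem 3.} Find an asymptotic formula for $4-K_d$, including the constant factor.\medskip

We solve Problems 1 and 2. Problem 3 is left open.

The following classical facts will be used \cite{Du,Po}. Let $f(x)=x+a_2x^2+\dots$ be univalent in the unit disc $\D$. Then
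\begin{equation}\label{growth}
\frac{|x|}{(1+|x|)^2}\le|f(x)|\le\frac{|x|}{(1-|x|)^2},
\end{equation}
the function $\log|f'|$ is bounded by an absolute constant for $|x|\le1/2$, and each omitted value $\gamma$ satisfies $|\gamma|\ge1/4$ and $|a_2+1/\gamma|\le2$. By the area theorem, a univalent function $1/y+\sum_{k\ge0}\gamma_ky^k$ in $\D$ omits a set of area $\pi(1-\sum k|\gamma_k|^2)$. Finally, if a holomorphic map $B:\D\to\D$ is analytic at a point $x$ of the unit circle and $|B(x)|=1$, then the boundary Schwarz lemma gives
\begin{equation}\label{julia}
|B'(x)|\ge\frac{1-|B(0)|}{1+|B(0)|}.
\end{equation}

\section{Construction of the associated mappings}\label{assoc}

Let $p$ be a normalized polynomial of degree $d$ with
$$
S(p)\ge K:=4(1-\varepsilon),
$$
where $\varepsilon>0$ is small. We associate with $p$ a locally univalent map of the disc into itself.

The critical values of $p$ are non-zero. Replacing $p$ by $p(az)/a$, we may assume that their least modulus is $1$. Then there is a critical point $b_0$ with $|b_0|\le1/K$, and $p$ has a normalized univalent inverse branch $g$ in $\D$. By the quarter theorem $|p|\le1$ for $|z|\le1/4$, so
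\begin{equation}\label{size}
|p(z)|\le20^d,\qquad |z|\le5 .
\end{equation}
There are fewer than $d$ critical values, and $\log(3/2)>1/5$. Hence we can choose $A\in[2,3]$ so that
\begin{equation}\label{level}
\bigl|\log|p(b)|-\log A\bigr|\ge\delta:=\frac1{10d}\qquad\text{whenever } p'(b)=0 .
\end{equation}

Let $\Omega$ be the component containing $0$ of the set
$$
\{z:\ |p(z)|<A,\ \ |p(z)/z|<K\}.
$$
It contains no critical points. By the maximum principle it is simply connected. Let $W:\D\to\Omega$ be conformal with $W(0)=0$. Since $\partial\Omega$ is piecewise analytic, $W$ extends continuously to the closed disc. The extension is injective. Indeed, if two boundary points had the same image, the corresponding radii would be mapped onto a Jordan curve. Its interior would lie in $\Omega$ by the maximum principle, and $W$ would be constant on an arc.

Put $r_0=1-2\varepsilon$. By \eqref{growth}, $|w/g(w)|\le(1+r_0)^2<K$ for $|w|<r_0$, so $g(r_0\D)\subset\Omega$. As $b_0\notin\Omega$, we get $r_0\le|W'(0)|\le1/(1-\varepsilon)$. Define
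$$
B=\frac{p\circ W}{A},\qquad \varphi(w)=W^{-1}(g(r_0w)).
$$
Both functions map $\D$ into $\D$, the map $\varphi$ is univalent, and
\begin{equation}\label{Bphi}
B'\ne0,\qquad B(\varphi(w))=\frac{r_0w}{A},\qquad \varphi(0)=0,\qquad|\varphi'(0)|\ge e^{-4\varepsilon}.
\end{equation}

The map $W$ is close to the Koebe function. The normalized function $f=W/W'(0)=x+a_2x^2+\dots$ omits a value of modulus at most $1/(Kr_0)$, so $|a_2|\ge2-12\varepsilon$. Rotate the variable $x$ to make $a_2$ positive, and write
$$
\sqrt{x/f(x)}=1-x+e(x),\qquad e(x)=\sum_{k\ge1}e_kx^k,\qquad 0\le e_1\le6\varepsilon .
$$
The univalent function $f(y^2)^{-1/2}$ omits a set of area
$$
\pi\Bigl(1-\frac{a_2^2}4-\sum_{k\ge2}(2k-1)|e_k|^2\Bigr)\le12\pi\varepsilon .
$$
On the annulus $\mathcal A=\{1<|z|<5\}$ the map $z\mapsto(z/W'(0))^{-1/2}$ has Jacobian bounded below. Therefore
\begin{equation}\label{area}
\area(\mathcal A\setminus\Omega)\le C\varepsilon .
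\end{equation}
Also $\sum k|e_k|^2\le C\varepsilon$, so the Hausdorff--Young and H\"older inequalities give
$$
\frac1{2\pi}\int_{-\pi}^{\pi}|e(e^{it})|^4dt\le\Bigl(\sum|e_k|^{4/3}\Bigr)^3\le\Bigl(\sum k|e_k|^2\Bigr)^2\sum k^{-2}\le C\varepsilon^2 .
$$
If $|t|\le1/10$ and $|W(e^{it})|<5$, then $|e(e^{it})|\ge\sqrt{r_0/5}-1/10>1/4$. Thus
\begin{equation}\label{short}
\operatorname{meas}\{t:\ |t|\le1/10,\ |W(e^{it})|<5\}\le C\varepsilon^2 .
\end{equation}

A component of the set $\{|x|=1:\ |W(x)|<5\}$ will be called a \emph{return arc} if $|W|\le1$ somewhere on it. By \eqref{short} it is not the whole circle, and by uniform continuity there are finitely many such arcs. At a point of $\partial\Omega$ with $|z|>1$ we have $|p(z)/z|<3<K$, and hence $|p(z)|=A$. In particular,
\begin{equation}\label{unimod}
|B|=1\quad\text{on the unit circle outside the return arcs.}
\end{equation}

\section{Auxiliary results}

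We start with a version of Fej\'er's extremal polynomial that vanishes at given nodes.

\begin{theorem}\label{trm1}
Let $t_1,\dots,t_m$ be distinct modulo $2\pi$, and let $N\ge m$. There is a trigonometric polynomial of degree at most $N$ of the form
$$
Q(t)=Q_1(t)\prod_{j=1}^m\bigl(1-\cos(t-t_j)\bigr),
$$
where $Q_1$ is a trigonometric polynomial with $0\le Q_1\le4^N$, such that
$$
\frac1{2\pi}\int_{-\pi}^{\pi}Q(t)\,dt=1,\qquad
\frac1{2\pi}\int_{-\pi}^{\pi}Q(t)\cos t\,dt\ge\cos\frac{(m+1)\pi}{N+2}.
$$
\end{theorem}

\begin{proof}
For $P(x)=\sum_{k=0}^N\alpha_kx^k$ the mean of $|P(e^{it})|^2\cos t$ is $\Re\sum\alpha_k\overline{\alpha_{k+1}}$. This Hermitian form has the eigenvectors and eigenvalues
$$
\Bigl(\sin\frac{(k+1)\nu\pi}{N+2}\Bigr)_{k=0}^N,\qquad\cos\frac{\nu\pi}{N+2},\qquad\nu=1,\dots,N+1 .
$$
The span of the first $m+1$ eigenvectors contains a unit vector for which $P(e^{it_j})=0$, $j=1,\dots,m$. Then $Q(t)=|P(e^{it})|^2$ has the required integrals.

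Write $P=P_1\prod_j(x-e^{it_j})$, so that $Q_1=2^m|P_1|^2$. The geometric means of $|P_1|$ and $|P|$ on the unit circle coincide and do not exceed $1$. Factoring $P_1$ and using Jensen's formula, we get $|P_1|\le2^{N-m}$ on the circle.
\end{proof}

{\bf Examples.} For $m=0$ this is the Fej\'er kernel that gives equality in \eqref{fejer}. For $N=3m+1$ the lower bound equals $1/2$, wherever the nodes are. This is the case we need.\medskip

The next lemma is the source of the triple logarithm in \eqref{main}. It is related to the principle that a harmonic function with few sign changes has a bounded doubling exponent, see \cite{NPS}.

\begin{lemma}\label{key}
Let $B:\D\to\D$ be holomorphic and continuous up to the boundary, with $B'\ne0$ in $\D$. Assume that $B$ is univalent for $|x|<1/50$, and that $|B(0)|\le1/2$, $|B'(0)|\le\tau$. Assume also that $|B(e^{it})|=1$ for $|t|\le7\pi/8$, except on $m\ge0$ arcs of length at most $\tau$ each. Then
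$$
\log(1/\tau)\le C^{m+1}.
$$
\end{lemma}

\begin{proof}
We may suppose that $\tau\le C_1^{-m-1}$ with a large absolute constant $C_1$, since otherwise the claim holds.

Enclose the closure of each exceptional arc in an open arc of length $2\tau$, add the arc $5\pi/6<|t|\le\pi$, and merge arcs whose closures meet. We obtain one arc of length at most $\pi/2$ and $m'\le m$ arcs of length at most $2m\tau$. At the remaining points of the circle $B$ is analytic by reflection, and $B'\ne0$ by \eqref{julia}.

Replace each of these $m'+1$ arcs by the hyperbolic geodesic of $\D$ with the same ends. This gives a circular polygon $\Delta\ni0$ with right angles. Let $\psi:\D\to\Delta$ be conformal, $\psi(0)=0$. Call the preimages of the geodesics \emph{bad} arcs, and the rest of the circle \emph{good}. The harmonic measure of an arc in $\D$ equals $1/2$ on its geodesic. So each bad arc is at most twice as long as the arc it came from. After a rotation the bad arcs are
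$$
t_0<|t|\le\pi\qquad\text{and}\qquad|t-t_j|<\ell_j,\quad j=1,\dots,m',
$$
where $t_0\ge\pi/2$ and $\ell_j\le2m\tau$.

The function $u=\log|(B\circ\psi)'|$ is harmonic in $\D$. It is continuous in the closed disc apart from logarithmic singularities at the ends of the bad arcs, so it is the Poisson integral of its boundary values. We have three estimates for it.

(a) On the good set $u\ge-\log3$, by \eqref{julia}.

(b) The map $\psi$ extends by reflection across each bad arc, and its values stay in $\D$. Cauchy's estimate gives $u(x)\le\log(1/s)$ on this arc, where $s$ is the distance from $x$ to its ends. Hence the integral of $u^+$ over each bad arc is at most $C$.

(c) By the Schwarz lemma $u(0)\le\log\tau$, and $B\circ\psi$ is univalent for $|x|<1/50$. So $|u-u(0)|\le C$ for $|x|\le1/100$. The Fourier coefficients of the boundary values therefore satisfy $|\hat u(k)|\le C\cdot100^{|k|}$ for $k\neq0$.

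Take $Q$ from Theorem \ref{trm1} with the nodes $t_1,\dots,t_{m'}$ and $N=3m'+1$. The mean of $(\cos t-\cos t_0)Q(t)$ is at least $1/2$. Now split each double zero $t_j$ and move its halves to the ends of the bad arc:
$$
T(t)=(\cos t-\cos t_0)\,Q_1(t)\prod_{j=1}^{m'}\bigl(\cos\ell_j-\cos(t-t_j)\bigr).
$$
This changes the polynomial by at most $C^{m+1}\tau$, so the mean of $T$ is at least $1/4$ if $C_1$ is large. Moreover, $\deg T\le3m+2$ and $|T|\le C^{m+1}$.

We have $T\ge0$ on the good set and $T\le0$ on the bad arcs. Using (a) and (b) on the left and (c) on the right, we obtain
$$
-C^{m+1}\le\frac1{2\pi}\int_{-\pi}^{\pi}u(e^{it})T(t)\,dt=\sum_{|k|\le3m+2}\hat u(k)\hat T(-k)\le\frac14\log\tau+C^{m+1}.
$$
The lemma follows.
\end{proof}

We also need an elementary form of Carleman's estimate for narrow domains.

\begin{lemma}\label{thin}
Let $v\ge0$ be continuous in the closed unit disc and subharmonic inside, and let the set $\{v>0\}$ have area $a>0$. Then $v(0)\le2e^{-c/a}\max v$.
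\end{lemma}

\begin{proof}
Let $q=\lfloor\pi/(16a)\rfloor$. We may assume $q\ge1$. Divide the disc into $q$ concentric rings of width $1/q$. In at least $q/2$ of them the set $\{v>0\}$ has area at most $2a/q$, which is at most half the area of a disc of diameter $1/q$. By the mean value inequality, the maximum of $v$ on the middle circle of such a ring is at most half its maximum on the outer circle. Thus $v(0)\le2^{-q/2}\max v$.
\end{proof}

The last lemma turns a locally univalent function into a polynomial. As in Hilbert's lemniscate theorem, a term of high degree is used which is negligible on a given set and dominant away from it.

\begin{lemma}\label{approx}
Let $H$ exceed a suitable absolute constant, and let $1\le K\le4$. Let $E$ be a closed Jordan region with
$$
\{|z|\le1/10\}\subset E\subset\{|z|\le H\}.
$$
Let $G$ be the Green function of its exterior with pole at infinity, extended by zero to $E$. Suppose that $f$ is normalized and holomorphic in $D=\{G<10/H\}$, and that
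$$
|f|\le e^H,\quad|f'|\ge e^{-H}\quad\text{in }D,\qquad|f(z)|\ge K|z|\quad\text{in }D\setminus E .
$$
Then for each integer $d\ge H^{10}$ there is a normalized polynomial $p$ of degree $d$ with $S(p)\ge K-1/H$.
\end{lemma}

\begin{proof}
Put $\eta=1/H$ and $E_k=\{G\le k\eta\}$. Outside $E$ we have $G=\log|\Psi|$, where $\Psi$ is the exterior conformal map. By L\"owner's inequality \cite{Po}, a univalent function $\gamma w+O(1)$ in $|w|>1$ has derivative of modulus at least $|\gamma|(1-|w|^{-2})$. The set $E_k$ has capacity at least $1/10$, so integration gives
\begin{equation}\label{gap}
\dist(E_k,\partial E_{k+1})\ge\eta^2/10,\qquad k\ge0 .
\end{equation}
Clearly $|z|\le He^{G(z)}$. The map $\Psi^{-1}$ omits $0$ in the disc of radius $|\Psi(z)|-1$ about $\Psi(z)$. By the quarter theorem,
\begin{equation}\label{logder}
|z\Psi'/\Psi|\ge(1-e^{-G})/4\ge\eta/5\qquad\text{where }G\ge\eta .
\end{equation}
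In particular $\partial E_1$ has length at most $CH^2$.

Let $\Pi_\nu$ be the Faber polynomial, that is, the polynomial part of $\Psi^\nu$. Outside $E_1$ the difference $\Pi_\nu-\Psi^\nu$ is the Cauchy integral of $\Psi^\nu$ over $\partial E_1$. By \eqref{gap},
\begin{equation}\label{faber}
|\Pi_\nu-\Psi^\nu|+|z(\Pi_\nu-\Psi^\nu)'|\le H^8e^{\nu\eta}\qquad\text{where }G\ge2\eta .
\end{equation}
In $D$ we have the Faber expansion $f=\sum_{\nu\ge0}f_\nu\Pi_\nu$, where the $f_\nu$ are Laurent coefficients of $f\circ\Psi^{-1}$ (see \cite{Ga}). Thus $|f_\nu|\le e^{H-9\nu\eta}$, while $|\Pi_\nu|\le2H^8e^{8\nu\eta}$ on $E_8$. Let $P$ be the partial sum over $\nu\le H^3$. With \eqref{gap} and Cauchy's estimate we get
\begin{equation}\label{close}
|P-f|+|P'-f'|\le e^{-3H}\quad\text{on }E_7 .
\end{equation}

Put $R=e^{-5d\eta}\Pi_d$ and $\tilde p=P+R$. This polynomial has degree $d$. By \eqref{logder} and \eqref{faber},
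\begin{equation}\label{R}
|R|\ge\tfrac12e^{d(G-5\eta)},\qquad|zR'|\ge\frac{d\eta}{10}|R|\qquad\text{where }G\ge3\eta .
\end{equation}
We look for the critical points of $\tilde p$ in three zones.\smallskip

{\it Case 1:} $G\le3\eta$. On $E_4$ we have $|R|\le2H^8e^{-d\eta}$, so $|R|+|R'|\le e^{-3H}$ on $E_3$. Hence $\tilde p\,'\ne0$ here. Also $|\tilde p(0)|+|\tilde p\,'(0)-1|\le2e^{-3H}$.\smallskip

{\it Case 2:} $G\ge7\eta$. Since $|zP'|\le e^{2H}$ on $E$, the maximum principle gives $|zP'|\le e^{2H+H^3G}\le e^{2H^3G}$. By \eqref{R}, $|zR'|\ge e^{2dG/7}$, which is larger. Again $\tilde p\,'\ne0$.\smallskip

{\it Case 3:} $3\eta\le G\le7\eta$. In $D\setminus E$ the function $\log|f|$ is harmonic, with absolute value at most $H$. So \eqref{gap} gives $|f'|\le CH^3|f|$ in this zone. At a critical point $b$ we have $R'(b)=-P'(b)$. By \eqref{close} and \eqref{R},
$$
|R(b)|\le\frac{10}{d\eta}|bP'(b)|\le CH^{-5}|f(b)| .
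$$
Consequently $|\tilde p(b)|\ge(1-CH^{-5})K|b|$.\smallskip

Since $|b|\ge1/10$, the polynomial $p=(\tilde p-\tilde p(0))/\tilde p\,'(0)$ has the required property.
\end{proof}

\section{Solution of the extremal problems}

\subsection{Upper estimate}

\begin{theorem}\label{trm2}
Let $\varepsilon>0$ be smaller than a suitable absolute constant. If a normalized polynomial of degree $d$ satisfies $S(p)\ge4(1-\varepsilon)$, then
$$
\log d\ge c\,\varepsilon^{-2}\log\log(1/\varepsilon).
$$
\end{theorem}

We use the notation of Section \ref{assoc}, and first count the return arcs.

\begin{lemma}\label{count}
The number $N$ of return arcs is at most $C\varepsilon\log d$.
\end{lemma}

\begin{proof}
Follow each return arc counterclockwise from its first end until $|W|=1$. The images are disjoint curves $\gamma_1,\dots,\gamma_N$ joining the two boundary circles of $\mathcal A$, and $|p|=A$ on them. Choose $z_j\in\gamma_j$ with $|z_j|=3$.

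By \eqref{level} there is a univalent function $\chi$ in $|s|<\delta$ with $\chi(0)=z_j$ and $p(\chi(s))=p(z_j)e^s$. It omits $0$, so $\delta|\chi'(0)|\le12$. By \eqref{growth}, $|\chi(s)-z_j|<0.7$ for $|s|\le\delta/20$. Hence the path $\chi(s)$, $0<s\le\delta/20$, lies in one component $O_j$ of $\mathcal A\cap\{|p|>A\}$. Denote its end by $z_j'$.

Let $v=\log(|p|/A)$ on $O_j$ and $v=0$ on the rest of $\mathcal A$. This function is subharmonic. We have $v(z_j')=1/(200d)$, and $v\le d\log20$ by \eqref{size}. Lemma \ref{thin}, applied in the unit disc about $z_j'$, gives
$$
\area O_j\ge c/\log d .
$$

The curves $\gamma_j$ cut $\mathcal A$ into parts, each bordering at most two of them, and $O_j$ lies in a part bordering $\gamma_j$. So at least $N/2$ of the $O_j$ are distinct. They all lie in $\mathcal A\setminus\Omega$, and \eqref{area} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trm2}]
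We look for a point near the unit circle at which Lemma \ref{key} applies.

Let $h=-\log|\varphi^{-1}|$ on $\varphi(\D)$ and $h=0$ on the rest of $\D$. The function $h(x)+\log|x|$ is subharmonic and non-positive. By \eqref{Bphi} its value at $0$ is at least $-4\varepsilon$. Put $y=10^4\varepsilon$ and $r=e^{-y}$. On the circle $|x|=r$ the non-negative function $y-h$ has mean at most $4\varepsilon$, so it exceeds $y/10$ on at most $1/250$ of the circle. Therefore the set
$$
\Theta=\{\theta:\ |\theta|\le1/20,\ \ h(re^{i\theta})\ge0.9y\}
$$
has measure at least $1/20$.

Let $\theta\in\Theta$, $a=re^{i\theta}$ and $w=\varphi^{-1}(a)$. Then $1-|w|^2\ge1.7y$. The function $q(s)=\log(s/\varphi(s))$ has non-negative real part in $\D$, and $\Re q(w)\le y/10$. Hence
$$
\left|1-\frac{w\varphi'(w)}{\varphi(w)}\right|\le|q'(w)|\le\frac{2\Re q(w)}{1-|w|^2}\le\frac12,
$$
and so $|\varphi'(w)|\ge1/3$. By the quarter theorem $\varphi(\D)$ contains the disc $|x-a|<y/10$. It follows from \eqref{Bphi} that $B$ is univalent in this disc, that $|B(a)|\le1/2$, and that $|B'(a)|\le3/2$.

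Consider the automorphism $\mu(x)=e^{i\theta}(x+r)/(1+rx)$ of $\D$. It maps $|x|<1/50$ into the disc just found, and $|\mu'(0)|\le2y$. On the arc $|\arg x|\le7\pi/8$ of the unit circle we have $c\varepsilon\le|\mu'|\le C\varepsilon$. The image $I_\theta$ of this arc is centred at $e^{i\theta}$ and has length at most $C\varepsilon$.

Let $m(\theta)$ be the number of return arcs meeting $I_\theta$. By \eqref{short} each of them has length at most $C\varepsilon^2$. In view of \eqref{unimod}, Lemma \ref{key} applies to $B\circ\mu$ with $\tau=C\varepsilon$. Thus
$$
m(\theta)\ge c\log\log(1/\varepsilon),\qquad\theta\in\Theta .
$$
On the other hand, a given return arc meets $I_\theta$ for a set of $\theta\in\Theta$ of measure at most $C\varepsilon$. Integrating over $\Theta$ and using Lemma \ref{count}, we obtain
$$
c\log\log(1/\varepsilon)\le C\varepsilon N\le C\varepsilon^2\log d . \qedhere
$$
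\end{proof}

\subsection{Lower estimate}

\begin{theorem}\label{trm3}
Let $\varepsilon>0$ be smaller than a suitable absolute constant. If
$$
\log d\ge C\,\varepsilon^{-2}\log\log(1/\varepsilon),
$$
then there is a normalized polynomial of degree $d$ with $S(p)\ge4(1-\varepsilon)$.
\end{theorem}

The general plan is due to Goel \cite{Go}. One takes a function that is large near the boundary of a disc except near finitely many points. Thin channels lead from these points to the place where the Koebe function has modulus close to $1/4$. Our task is to carry out this plan at the cost in degree permitted by Theorem \ref{trm2}. No result of \cite{Go} is assumed.

\begin{proof}
Let $n$ be a large integer, and put
$$
M=5\log n,\qquad\beta=\frac{\log M}{n},\qquad L=\frac n\beta,\qquad\omega=e^{2\pi i/n}.
$$
We shall verify the hypotheses of Lemma \ref{approx} with $K=4-C\beta$ and $H=e^{CL}$.\smallskip

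{\it Step 1. Two conformal maps.} Let $k(x)=x/(1-x)^2$, $\lambda=1-e^{-i\beta}$ and $\kappa=(8M)^{-1/n}=1+O(\beta)$. For $x\in\D$ put
$$
\zeta=\frac{x}{\kappa(1-x^n)^{2/n}},\qquad\xi=\frac{x}{(1-x^n)^{\lambda/n}},
$$
$$
w=\zeta^n=8Mk(x^n),\qquad\sigma=\frac{1+x^n}{1-x^n}=\sqrt{1+\frac{w}{2M}} .
$$
The function $\zeta$ is a multiple of the $n$-symmetric Koebe function. It maps $\D$ conformally onto $\{\zeta:\zeta^n\notin(-\infty,-2M]\}$ and preserves the sectors $|\arg x-2\pi j/n|\le\pi/n$. Differentiation gives
\begin{equation}\label{der}
\frac{x\zeta'}{\zeta}=\sigma,\qquad e^{i\beta/2}\,\frac{x\xi'}{\xi}=\cos\frac\beta2+i\sigma\sin\frac\beta2 .
\end{equation}
Since $\Re\sigma>0$ and $\lambda=2ie^{-i\beta/2}\sin(\beta/2)$, we have $\Re\bigl(x\xi'/(\lambda\xi)\bigr)>0$. By \v Spa\v cek's theorem on spirallike functions \cite[\S2.7]{Du}, $\xi$ is univalent, and the complement of $\xi(\D)$ is invariant under multiplication by $e^{s\lambda}$, $s\ge0$.

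From $\xi/x=((1+\sigma)/2)^{\lambda/n}$ we get
\begin{equation}\label{xi}
\begin{split}
\log|\xi/x|&=\frac{1-\cos\beta}{n}\log\frac{|1+\sigma|}2+O(\beta/n),\\
\arg(\xi/x)&=\frac{\sin\beta}{n}\log\frac{|1+\sigma|}2+O(\beta^2/n).
\end{split}
\end{equation}
\smallskip

{\it Step 2. The region.} For $0\le j<n$ let $h_j$ be the least positive number congruent to $\pi/2$ modulo $2\pi$ such that
\begin{equation}\label{hj}
\frac{2\pi j}{n}+\frac{\sin\beta}{2n}\log h_j\ge3\pi .
\end{equation}
Then $cL\le\log h_j\le CL$. Consider the polygons
$$
\mathcal P_j=\{w:\ -M-|\Im w|\le\Re w\le h_j,\ \ |\Im w|\le h_j\}.
$$
Each has two \emph{slanted} sides issuing from $-M$, and three \emph{far} sides. Put
$$
U=\bigcup_j\{\omega^jw^{1/n}:\ w\in\mathcal P_j,\ |\arg w|\le\pi\}.
$$
This set is starlike with a continuous radial function, so it is a closed Jordan region. Define $U'$ in the same way from the open $1/10$-neighbourhoods of the $\mathcal P_j$. On $U'$ we have $|w+2M|\ge M/2$ and $|\arg(w+2M)|\le3\pi/4$, whence
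\begin{equation}\label{sigma}
\Re\sigma\ge c\,(1+|\sigma|).
\end{equation}

By \eqref{xi}, $\log|\xi/x|=O(\beta)$ whenever $|w|\le10\max_jh_j$. So for these points $|\xi|\le\rho_1:=1+C_0\beta$, with an absolute constant $C_0>0$. Put $\rho=\rho_1+2\beta$ and
$$
z=Z(\zeta)=\rho\,k(\xi/\rho),\qquad E=Z(U).
$$
The map $Z$ is univalent near the closure of $U'$. By \eqref{der} and \eqref{sigma}, $|d\xi/d\zeta|\le C$ on $U'$. Hence
\begin{equation}\label{Zbound}
|Z|\le n^2,\qquad|Z'|\le Cn^3\qquad\text{on }U'.
\end{equation}
The points with $|x|<1/2$ correspond to points of $U$, and $dz/dx=1$ at the origin. By the quarter theorem $E$ contains the disc $|z|<1/8$.

Suppose that $\zeta$ lies in the $j$-th sector and that $w$ is within $1/10$ of a far side of $\mathcal P_j$. Then $x=\omega^j(1+O(1/n))$ and $\log|1+\sigma|=\frac12\log h_j+O(\log M)$. By \eqref{xi} and \eqref{hj}, $\xi=-1+O(\beta)$. Therefore
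\begin{equation}\label{tip}
|Z|=1/4+O(\beta)\qquad\text{near the far sides.}
\end{equation}
\smallskip

{\it Step 3. The function.} We use the classical entire function without critical points
$$
F(\zeta)=\int_0^\zeta e^{-s^n}ds,
$$
and put $f=\kappa F\circ Z^{-1}$ on $Z(U')$. This function is normalized. Since $|w|\le e^{CL}$ on $U'$, it follows from \eqref{Zbound} that
\begin{equation}\label{fbound}
|f|\le\exp(e^{CL}),\qquad|f'|\ge\exp(-e^{CL}).
\end{equation}
For $\zeta=\omega^jw^{1/n}$ with $|\arg w|\le\pi$ and $|w|\ge1$,
\begin{equation}\label{F}
\begin{split}
\omega^{-j}F(\zeta)&=\Gamma\Bigl(1+\frac1n\Bigr)-\frac1n\int_w^\infty e^{-s}s^{\frac1n-1}ds\\
&=\Gamma\Bigl(1+\frac1n\Bigr)-\frac1ne^{-w}w^{\frac1n-1}\bigl(1+O(1/|w|)\bigr),
\end{split}
\end{equation}
uniformly in $n$. To see this, integrate by parts along the ray from $w$ in the direction $e^{\pm i\pi/4}$, with the sign of $\arg w$. On this ray $|s|\ge|w|/\sqrt2$.

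For a point of $U'\setminus U$, the number $w$ is within $1/10$ of a side of the corresponding polygon. There are three possibilities.

Near a slanted side, $-\Re w\ge M-1$ and $|w|\le2|\Re w|$. Then \eqref{F} gives $|F|\ge n^3$, so $\kappa|F|\ge4|Z|$ by \eqref{Zbound}.

Near the side $\Re w=h_j$, the last term in \eqref{F} has modulus less than $1/n$. So $|F|\ge1-C/n$.

Near the side $\Im w=h_j$, the last term, taken with its minus sign, has argument
$$
\pi-\Im w-(1-1/n)\arg w+o(1).
$$
Here $\pi/4-o(1)\le\arg w\le3\pi/4+o(1)$ and $h_j\equiv\pi/2$. Modulo $2\pi$, the argument is therefore at most $\pi/4+1/10+o(1)$ in absolute value. The term has positive real part, and again $|F|\ge1-C/n$. The side $\Im w=-h_j$ is symmetric.

Together with \eqref{tip}, this proves
\begin{equation}\label{collar}
|f(z)|\ge(4-C\beta)|z|\qquad\text{on }Z(U')\setminus E .
\end{equation}
\smallskip

{\it Step 4. The Green function.} Let $G$ be the Green function of the exterior of $E$. We claim that
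\begin{equation}\label{green}
G\ge e^{-CL}\qquad\text{on }Z(\partial U').
\end{equation}
Let $X$ be the image of $U$ in the $\xi$-plane. The function $v(\xi)=G(\rho k(\xi/\rho))$ is positive and harmonic in $\{|\xi|<\rho\}\setminus X$. We use Harnack's inequality in the following form. Along a path, $\log v$ changes by at most $2\int ds/\varrho$, where $\varrho$ is the radius of a disc about the current point in which $v$ is positive and harmonic.

Since $E\subset\{|z|\le\rho k(\rho_1/\rho)\}$, we have $v(\rho_1+\beta)\ge\log(1+\beta/\rho_1)$. Moving along the circle $|\xi|=\rho_1+\beta$, we get $v\ge c\beta e^{-C/\beta}\ge e^{-CL}$ on the whole of it.

By the quarter theorem, \eqref{der} and \eqref{sigma}, the distance from a point of $X$ to the complement of $\xi(\D)$ is at least
$$
\frac{1-|x|^2}{4}|\xi'(x)|\ge\frac{1-|x|^{2n}}{4n}|\xi'(x)|\ge\frac{\Re\sigma}{n|1+\sigma|^2}\cdot c\beta\,\Re\sigma\ge\frac{c_1}{L},
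$$
with an absolute constant $c_1\in(0,1)$.

Let $x_0^n=-1$. The point $\xi_0=x_02^{-\lambda/n}$ lies on the boundary of $\xi(\D)$, and $1-\beta\le|\xi_0|\le1$. The spiral $\xi_0e^{s\lambda}$, $s\ge0$, stays in the complement of $\xi(\D)$. Since $\Re\lambda/|\lambda|=\sin(\beta/2)$, it reaches the circle $|\xi|=\rho_1+\beta$ after a length at most $C$. Hence $v\ge e^{-CL}$ in the disc $|\xi-\xi_0|\le c_1/(2L)$.

On the radius leading to $x_0$ we have $|\xi'|\le C$. So this disc contains the image of $x=(1-L^{-2})x_0$. The corresponding value $w_0$ of $w$ is real, and $L^{-4}\le w_0+2M\le1$. Thus $v\ge e^{-CL}$ over $w_0$, on both edges of every sector.

It remains to move, in the $j$-th sector, from $w_0$ to a point $w$ with $\dist(w,\mathcal P_j)=1/10$. Assume $\Im w\ge0$; the other case is the same. We work in the domain
$$
\mathcal G_j=\{|w|<10h_j\}\setminus\bigl(\mathcal P_j\cup(-\infty,-2M]\bigr).
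$$
As a function of $w$, $v$ is positive and harmonic in every disc contained in $\mathcal G_j$ with centre in the closed upper half-plane. (Across $(-2M,-M)$ we pass to the next sector, and all the polygons coincide in $|w|\le2M$.)

Let $\ell$ be the ray $\arg(w+M)=7\pi/8$. If $w$ is near a slanted side, go to $\ell$ along a circle centred at $-M$. If $w$ is near a far side, go away from the polygon to the circle $|w|=3h_j$, and follow this circle to $\ell$. Then move along $\ell$ to the circle $|w+M|=M/2$, along this circle to $-3M/2$, and along the real axis to $w_0$.

Each circular piece contributes $O(1)$ to $\int|dw|/\dist(w,\partial\mathcal G_j)$. On each straight piece the distance to the boundary is comparable to a linear function with values between $L^{-4}$ and $10h_j$, so the piece contributes $O(\log h_j+\log L)$. The total is $O(L)$, and \eqref{green} follows.\smallskip

{\it Step 5. The polynomial.} Let $H=e^{CL}$ with $C$ large. The set $\{G<10/H\}$ is connected and contains $E$. By \eqref{green} it lies in $Z(U')$. Now \eqref{Zbound}, \eqref{fbound} and \eqref{collar} allow us to apply Lemma \ref{approx}. It gives a normalized polynomial of degree $d$ with
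$$
S(p)\ge4-C\,\frac{\log M}{n}\qquad\text{whenever}\qquad\log d\ge C\,\frac{n^2}{\log M}.
$$
Take $n=\lceil C_2\varepsilon^{-1}\log\log(1/\varepsilon)\rceil$ with a large absolute constant $C_2$. Then $\log M\sim\log\log(1/\varepsilon)$, and the theorem follows.
\end{proof}

\textbf{\textit{Corollary.}} The estimates \eqref{main} hold for all large $d$. For all small $\varepsilon$,
$$
c\,\frac{\log\log(1/\varepsilon)}{\varepsilon^2}\le\log d(\varepsilon)\le C\,\frac{\log\log(1/\varepsilon)}{\varepsilon^2}.
$$

The second claim is Theorems \ref{trm2} and \ref{trm3} together. For the first, put $\varepsilon=a\sqrt{\log\log\log d/\log d}$ with $a>0$ fixed. Then
$$
\varepsilon^{-2}\log\log(1/\varepsilon)\sim a^{-2}\log d,\qquad d\to\infty .
$$
For small $a$, Theorem \ref{trm2} gives $K_d\le4(1-\varepsilon)$. For large $a$, Theorem \ref{trm3} gives $K_d\ge4(1-\varepsilon)$.

\section{Conclusion}

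The estimates of \cite{BMN,CFL,FS} improve Smale's constant by a quantity of order $1/d$, and that of \cite{Cr} by a quantity of order $1/\sqrt d$. By \cite{Go}, no improvement independent of the degree is possible. Formula \eqref{main} closes the gap between these results up to a constant factor.

The order is explained by two counts. If $S(p)\ge4(1-\varepsilon)$, the domain $\Omega$ leaves free an area of order at most $\varepsilon$ in the annulus $\mathcal A$, while a return of its boundary takes an area of order at least $1/\log d$. So there are at most $C\varepsilon\log d$ returns. The polynomials of Theorem \ref{trm1} show that at least $c\,\varepsilon^{-1}\log\log(1/\varepsilon)$ are needed. The construction uses this number of channels, up to a constant.

We have not tried to optimize the constants, and our estimates say nothing new for small degrees. We do not know whether
$$
(4-K_d)\sqrt{\frac{\log d}{\log\log\log d}}
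$$
has a limit.

\end{document}
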